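\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ka}{\kappa}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Mk}{\mathcal{M}_\kappa}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\rest}{\restriction}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\non}{non}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{claim}[definition]{Claim}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{Question}[definition]{Question}
\theoremstyle{remark}
\newtheorem{Remark}{Remark}

\title{A New Arrow in Cicho\'n's Diagram at Successor Cardinals}
\author{Claude}
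\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare the uniformity and the covering number of the meagre ideal on the generalized Cantor space $2^\ka$. It has been open whether $\cov(\Mk)<\non(\Mk)$ is consistent with $\ka^{<\ka}=\ka$. We show that for successor cardinals $\ka>\omega_1$ it is not: ZFC proves that $\ka^{<\ka}=\ka$ implies $\non(\Mk)\le\cov(\Mk)$. The same holds at $\omega_1$ under $\diamondsuit$. The middle part of Cicho\'n's diagram is therefore a chain at these cardinals, unlike at $\omega$. The proof places the bounding number of a filter generated by a $\diamondsuit$-sequence between the two invariants. We also show that, for every successor $\ka=\ka^{<\ka}$, a forcing that adds a dominating function on $\ka$ and no shorter sequences must add a Cohen subset of $\ka$.
\end{abstract}

\section{Introduction}

We fix an infinite cardinal $\lambda$, write $\ka=\lambda^+$ and assume, unless the contrary is stated, that $\ka^{<\ka}=\ka$. The length of $t\in2^{<\ka}$ is denoted by $|t|$, and the sets
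$$[t]=\{\eta\in2^\ka\mid t\subset\eta\}$$
generate the topology of $2^\ka$. A set is \emph{meagre} if it is a union of $\ka$ nowhere dense sets, and $\Mk$ is the ideal of meagre sets. The \emph{uniformity} $\non(\Mk)$ is the least size of a non-meagre set. The \emph{covering number} $\cov(\Mk)$ is the least number of meagre sets that cover $2^\ka$. Further, $\add(\Mk)$ is the least number of meagre sets whose union is not meagre, and $\cof(\Mk)$ is the least size of a cofinal subset of $(\Mk,\subseteq)$. For $f,g\in\ka^\ka$ we write $f\le^*g$ if $f(\alpha)\le g(\alpha)$ for all large enough $\alpha$. The least size of a $\le^*$-unbounded family is $\bb_\ka$, and the least size of a $\le^*$-cofinal family is $\dd_\ka$.

These six cardinals form the middle part of Cicho\'n's diagram, and they make sense at every regular cardinal. The following is known from the work of Brendle, Brooke-Taylor, Friedman and Montoya \cite[Observation 17]{BBFM} and of Brendle \cite[Section 2]{Br22}.

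\begin{thm*}
If $\ka$ is regular and uncountable and $\ka^{<\ka}=\ka$, then $\bb_\ka\le\non(\Mk)$, $\cov(\Mk)\le\dd_\ka$,
$$\add(\Mk)=\min\{\bb_\ka,\cov(\Mk)\}\quad\text{and}\quad\cof(\Mk)=\max\{\dd_\ka,\non(\Mk)\}.$$
\end{thm*}

This theorem does not compare $\non(\Mk)$ with $\cov(\Mk)$. At $\omega$ no comparison is provable: the uniformity is the smaller one in the Cohen model and the larger one in the random model \cite{BJ95}. The Cohen model has a counterpart at every $\ka=\ka^{<\ka}$ \cite[Section 4]{BBFM}. The inequality $\cov(\Mk)<\non(\Mk)$ is easy to obtain if the assumption $\ka^{<\ka}=\ka$ is dropped, because $2^{<\ka}>\ka$ implies $\cov(\Mk)=\ka^+$ and $\non(\Mk)\ge2^{<\ka}$ (\cite{La92,BHZ}, see \cite[Observation 23]{BBFM}).

Whether $\cov(\Mk)<\non(\Mk)$ is consistent with $\ka^{<\ka}=\ka$ has remained open. It is one of the ``horizontal'' problems surveyed by van der Vlugt \cite{vdV}. Shelah \cite[Problem 0.5]{Sh20} asks about the stronger inequality $\cov(\Mk)<\bb_\ka$ in the setting of inaccessible cardinals. For successor cardinals, \cite[Question 24]{BBFM} asks about the equalities $\bb_\ka=\non(\Mk)$ and $\cov(\Mk)=\dd_\ka$, which together would exclude it. We settle the problem at all successor cardinals above $\omega_1$ by proving the opposite inequality
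$$\non(\Mk)\le\cov(\Mk)$$
in Theorem~\ref{thm:main}. At $\omega_1$ our proof needs $\diamondsuit$, and we claim nothing about limit cardinals.

The method shares its use of $\diamondsuit$-guessing with an argument from Borel reducibility. Hyttinen, Kulikov and Moreno \cite[Lemma 2.3]{HKM} reduce the isomorphism relation of a classifiable theory to equality modulo the non-stationary ideal. They use a $\diamondsuit$-sequence to fix a reference structure at each level $\alpha$, and they record how the restriction of a model to $\alpha$ compares with it. Two models that are processed independently can then be told apart at the levels where one of them is guessed. We do something similar with meagre sets. We record at each level what a meagre set does to the guessed nodes, and this turns the set into a function in $\ka^\ka$. Two such functions can be compared at the levels where the guess is correct.

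The closest earlier results are the following. For inaccessible $\ka$, Landver \cite{La92} and Blass, Hyttinen and Zhang \cite{BHZ} characterized $\cov(\Mk)$ and $\non(\Mk)$ by eventually different functions. For successor $\ka$, Hyttinen \cite{Hy06} and Matet and Shelah \cite{MS} showed that the invariants of eventual difference are $\bb_\ka$ and $\dd_\ka$. We borrow from this line of work the device of listing the ordinals below a bound in order type $\lambda$ and diagonalizing against the list.

Meagre sets will be coded as follows.

\begin{definition}[Extension maps]
An \emph{extension map} is a partial function $e$ from $2^{<\ka}$ to $2^{<\ka}$ such that $t\subsetneq e(t)$ for all $t\in\dom e$. It is \emph{total} if $\dom e=2^{<\ka}$. For total $e$ let
$$N_e=\{\eta\in2^\ka\mid e(\eta\rest\alpha)\subset\eta\text{ holds only for boundedly many }\alpha<\ka\}.$$
\end{definition}

By a \emph{filter} we always mean a proper $\ka$-complete filter on $\ka$ that contains the co-bounded sets. A set $Y\subseteq\ka$ is \emph{$\F$-positive} if $\ka\setminus Y\notin\F$. Positive sets are unbounded, and they stay positive when intersected with a member of $\F$. If a union of $\lambda$ sets is positive, then so is one of them.

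\begin{definition}[Domination modulo a filter]
For a filter $\F$ and $f,g\in\ka^\ka$ we write $f\le_\F g$ if $\{\alpha\mid f(\alpha)\le g(\alpha)\}\in\F$, and we define $f<_\F g$ in the same way. The least size of a $\le_\F$-unbounded subset of $\ka^\ka$ is denoted by $\bb_\F$.
\end{definition}

Clearly $\ka<\bb_\ka\le\bb_\F$. Every family of size less than $\bb_\F$ has a strict $<_\F$-bound, since we can add $1$ to a bound. The cardinal $\bb_\F$ is regular. Otherwise we could split an unbounded family of size $\bb_\F$ into fewer than $\bb_\F$ smaller pieces, bound each piece, and then bound the bounds.

For stationary $X\subseteq\ka$ let $\F_X$ be the filter of all $Y$ such that $X\setminus Y$ is non-stationary. We write $S^\ka_\omega$ for $\{\alpha<\ka\mid\cf(\alpha)=\omega\}$.

\section{Reduction to $\le_\F$}

We first check that the sets $N_e$ generate the meagre ideal.

\begin{lemma}\label{lem:basis}
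Every $N_e$ is meagre, and every meagre set is contained in some $N_e$.
\end{lemma}
\begin{proof}
For $\beta<\ka$ the set $\bigcup\{[e(t)]\mid |t|\ge\beta\}$ is open and dense, and $N_e$ is the union of the complements of these sets.

Suppose $N=\bigcup_{\beta<\ka}K_\beta$ with each $K_\beta$ nowhere dense. Given $t$, extend it successively so as to avoid $K_\beta$ for each $\beta<|t|$, taking unions at limits. As $\ka$ is regular, this gives $e(t)\supsetneq t$ in $2^{<\ka}$ with $[e(t)]\cap K_\beta=\emptyset$ for all $\beta<|t|$. If $\eta\notin N_e$, then for every $\beta$ there is $\alpha>\beta$ with $\eta\in[e(\eta\rest\alpha)]$, and so $\eta\notin K_\beta$. Hence $N\subseteq N_e$.
\end{proof}

We will use $\diamondsuit$ through the filter generated by its sets of correct guesses.

\begin{definition}[Guessing filters]
Let $P=(P_\alpha)_{\alpha<\ka}$ be a sequence with $P_\alpha\subseteq2^\alpha$ and $|P_\alpha|\le\lambda$. For $\eta\in2^\ka$ let
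$$G(\eta)=\{\alpha<\ka\mid\eta\rest\alpha\in P_\alpha\}.$$
A filter is a \emph{guessing filter for $P$} if it contains every club and every set $G(\eta)$. It is a \emph{guessing filter} if it is one for some $P$.
\end{definition}

The second part of the next lemma is Gregory's argument \cite{Gr76}.

\begin{lemma}\label{lem:exist}
\begin{enumerate}
\item If $\diamondsuit_\ka$ holds, then there is a guessing filter.
\item If $\lambda^\omega=\lambda$, then there is $P$ such that $\F_X$ is a guessing filter for $P$ whenever $X\subseteq S^\ka_\omega$ is stationary. The same $P$ has this property in every generic extension with no new sequences of ordinals of length less than $\ka$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. Let $(S_\alpha)_{\alpha<\ka}$ be a $\diamondsuit_\ka$-sequence and let $j\colon\lambda\times\ka\to\ka$ be a bijection. For $i<\lambda$ define $t_{\alpha,i}\in2^\alpha$ by
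$$t_{\alpha,i}(\beta)=1\iff j(i,\beta)\in S_\alpha,$$
and put $P_\alpha=\{t_{\alpha,i}\mid i<\lambda\}$. Given $(\eta_i)_{i<\lambda}$ in $2^\ka$, let $A=\{j(i,\beta)\mid\eta_i(\beta)=1\}$. There are stationarily many $\alpha$ with $j[\lambda\times\alpha]=\alpha$ and $S_\alpha=A\cap\alpha$. For these $\alpha$ we have $t_{\alpha,i}=\eta_i\rest\alpha$ for all $i$. So $\bigcap_{i<\lambda}G(\eta_i)$ is stationary. It follows that the clubs and the sets $G(\eta)$ generate a proper $\ka$-complete filter.

2. Enumerate $2^{<\ka}$ as $\{u_\xi\mid\xi<\ka\}$. Let $P_\alpha$ consist of those $t\in2^\alpha$ that are unions of countably many $u_\xi$ with $\xi<\alpha$. Then $|P_\alpha|\le\lambda^\omega=\lambda$. Given $\eta\in2^\ka$, there is a club of $\alpha$ such that $\eta\rest\beta\in\{u_\xi\mid\xi<\alpha\}$ for all $\beta<\alpha$. Every such $\alpha$ of cofinality $\omega$ is in $G(\eta)$. In an extension as in the statement, $\ka$ is still regular, the $u_\xi$ still enumerate $2^{<\ka}$, and the definition gives the same $P$. So the argument applies there too.
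\end{proof}

There are $\ka^\lambda=\ka$ extension maps whose domain has size at most $\lambda$. We fix an enumeration $\{\varphi_\xi\mid\xi<\ka\}$ of them without repetitions.

\begin{definition}[The trace of an extension map]
Let $P$ be given. For a total extension map $e$, define $f_e\in\ka^\ka$ by
$$\varphi_{f_e(\alpha)}=e\rest P_\alpha.$$
\end{definition}

The following lemma is the main step. It plays the role of \cite[Lemma 2.3]{HKM}.

\begin{lemma}\label{lem:key}
There is a continuous function $R\colon\ka^\ka\to2^\ka$ with the following property. Suppose $\F$ is a guessing filter for $P$, $e$ is a total extension map and $g\in\ka^\ka$. If $\{\alpha\mid g(\alpha)=f_e(\alpha)\}$ is $\F$-positive, then $R(g)\notin N_e$.
\end{lemma}
\begin{proof}
Given $g$, we define a strictly increasing sequence $(t_\nu)_{\nu<\ka}$ in $2^{<\ka}$. Let $t_0=\emptyset$ and take unions at limits. If $t_\nu$ has length $\alpha$, let
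$$t_{\nu+1}=\begin{cases}\varphi_{g(\alpha)}(t_\nu)&\text{if }t_\nu\in\dom\varphi_{g(\alpha)},\\ t_\nu{}^\frown0&\text{otherwise.}\end{cases}$$
Put $R(g)=\bigcup_{\nu<\ka}t_\nu$. Since $R(g)\rest\alpha$ depends only on $g\rest\alpha$, the function $R$ is continuous.

Let $\eta=R(g)$. The set $C=\{|t_\nu|\mid\nu<\ka\}$ is a club, so $C\cap G(\eta)\in\F$. By the assumption on $g$, the set
$$Y=\{\alpha\in C\cap G(\eta)\mid g(\alpha)=f_e(\alpha)\}$$
is positive, and therefore unbounded. Let $\alpha\in Y$. Since $\alpha\in C$, there is $\nu$ with $t_\nu=\eta\rest\alpha$. Since $\alpha\in G(\eta)$, we have $t_\nu\in P_\alpha$. Finally, $\varphi_{g(\alpha)}=e\rest P_\alpha$. Thus the first case of the recursion applies at $\nu$, and
$$e(\eta\rest\alpha)=t_{\nu+1}\subset\eta.$$
As this holds for unboundedly many $\alpha$, we get $\eta\notin N_e$.
\end{proof}

We cannot use the whole level $2^\alpha$ in place of $P_\alpha$, as one does for inaccessible $\ka$. For $\alpha\ge\lambda$ that level has size $\ka$, and the restriction of $e$ to it cannot be coded by an ordinal below $\ka$. Nor is it enough to record $e$ only at the node that the construction has reached, because then the function that $g$ has to match would depend on $g$. The sequence $P$ removes this circularity. It is fixed before both $e$ and $g$, and it still contains the right node on a set in $\F$.

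To pass from agreement to domination we use the fact that $\ka$ is a successor. For each $0<\beta<\ka$ fix a surjection $\pi_\beta\colon\lambda\to\beta$, and let $\pi_0$ be constantly $0$. For $h\in\ka^\ka$ and $i<\lambda$ define $h^i\in\ka^\ka$ by
$$h^i(\alpha)=\pi_{h(\alpha)}(i).$$
Then for all $f,h\in\ka^\ka$,
\begin{equation}\label{eq:list}
\{\alpha\mid f(\alpha)<h(\alpha)\}\subseteq\bigcup_{i<\lambda}\{\alpha\mid f(\alpha)=h^i(\alpha)\}.
\end{equation}

\begin{corollary}\label{cor:attempts}
Suppose $\F$ is a guessing filter for $P$ and $e$ is a total extension map. If $\{\alpha\mid f_e(\alpha)<h(\alpha)\}$ is $\F$-positive, then $R(h^i)\notin N_e$ for some $i<\lambda$.
\end{corollary}
\begin{proof}
By \eqref{eq:list} there is $i$ such that $\{\alpha\mid f_e(\alpha)=h^i(\alpha)\}$ is positive. Apply Lemma~\ref{lem:key}.
\end{proof}

\begin{Remark}
For total $e$ let $X_e=\{R((f_e+1)^i)\mid i<\lambda\}$. Given $e$ and $e'$, at least one of the sets $\{\alpha\mid f_e(\alpha)\le f_{e'}(\alpha)\}$ and $\{\alpha\mid f_{e'}(\alpha)\le f_e(\alpha)\}$ is positive. Hence
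$$X_{e'}\not\subseteq N_e\quad\text{or}\quad X_e\not\subseteq N_{e'}.$$
So of any two meagre sets, one produces a point that escapes the other. This symmetry is what lies behind the new inequality.
\end{Remark}

\begin{theorem}\label{thm:non}
If $\F$ is a guessing filter, then $\non(\Mk)\le\bb_\F$.
\end{theorem}
\begin{proof}
Let $H$ be a $\le_\F$-unbounded family of size $\bb_\F$, and let
$$X=\{R(h^i)\mid h\in H,\ i<\lambda\}.$$
Then $|X|\le\bb_\F$. Let $e$ be a total extension map. There is $h\in H$ with $h\not\le_\F f_e$, which means that $\{\alpha\mid f_e(\alpha)<h(\alpha)\}$ is positive. By Corollary~\ref{cor:attempts}, $X\not\subseteq N_e$. By Lemma~\ref{lem:basis}, $X$ is not meagre.
\end{proof}

\section{The Covering Number}

Corollary~\ref{cor:attempts} gives $\lambda$ points, and the one that escapes $N_e$ depends on $e$. For the covering number we need a single point that escapes many meagre sets at once. We get it by splitting $\ka$ with an Ulam matrix and diagonalizing over the pieces.

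\begin{lemma}\label{lem:merge}
Let $\F$ be a filter and let $A\subseteq\ka^\ka$ have size less than $\bb_\F$. Then there is $g\in\ka^\ka$ such that $\{\alpha\mid g(\alpha)=f(\alpha)\}$ is $\F$-positive for every $f\in A$.
\end{lemma}
\begin{proof}
We begin with Ulam's classical observation.

\begin{claim}
There are $\ka$ pairwise disjoint $\F$-positive sets.
\end{claim}
\begin{proof}
For $\xi<\ka$ and $n<\lambda$ let $U_{\xi,n}=\{\alpha>\xi\mid\pi_\alpha(n)=\xi\}$. For fixed $\xi$ these $\lambda$ sets cover $\ka\setminus(\xi+1)$, so there is $n(\xi)$ such that $U_{\xi,n(\xi)}$ is positive. Some $n<\lambda$ equals $n(\xi)$ for $\ka$ many $\xi$. For fixed $n$ the sets $U_{\xi,n}$ are pairwise disjoint.
\end{proof}

Index the sets given by the claim as $Z_{\xi,i}$, for $\xi<\ka$ and $i<\lambda$. Since $|A|<\bb_\F$, there is $h\in\ka^\ka$ with $f<_\F h$ for all $f\in A$.

Let $f\in A$, $\xi<\ka$ and $i<\lambda$. The set $\{\alpha\in Z_{\xi,i}\mid f(\alpha)<h(\alpha)\}$ is positive. By \eqref{eq:list} we can choose $j_f(\xi,i)<\lambda$ such that
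\begin{equation}\label{eq:piece}
\{\alpha\in Z_{\xi,i}\mid f(\alpha)=h^{j_f(\xi,i)}(\alpha)\}\text{ is positive.}
\end{equation}

Enumerate the functions from $\lambda$ to $\lambda$ as $\{s_\zeta\mid\zeta<\ka\}$. For $f\in A$ choose $f'\in\ka^\ka$ so that
$$s_{f'(\xi)}(i)=j_f(\xi,i)\quad\text{for all }\xi<\ka\text{ and }i<\lambda.$$
There are fewer than $\bb_\F$ functions $f'$, so there is $k\in\ka^\ka$ with $f'<_\F k$ for all $f\in A$. Put
$$j(\xi,i)=s_{k^i(\xi)}(i),$$
and define
$$g(\alpha)=\begin{cases}h^{j(\xi,i)}(\alpha)&\text{if }\alpha\in Z_{\xi,i},\\ 0&\text{if $\alpha$ is in none of the sets }Z_{\xi,i}.\end{cases}$$

Let us show that $g$ is as required. Fix $f\in A$. Pick $\xi$ with $f'(\xi)<k(\xi)$, and then pick $i<\lambda$ with $k^i(\xi)=f'(\xi)$. We have
$$j(\xi,i)=s_{f'(\xi)}(i)=j_f(\xi,i).$$
Therefore $g$ and $f$ agree on the positive set in \eqref{eq:piece}.
\end{proof}

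\begin{theorem}\label{thm:cov}
If $\F$ is a guessing filter, then $\bb_\F\le\cov(\Mk)$.
\end{theorem}
\begin{proof}
Suppose we are given fewer than $\bb_\F$ meagre sets. By Lemma~\ref{lem:basis} we may assume that they are the sets $N_e$, $e\in E$, where $|E|<\bb_\F$. Let $g$ be given by Lemma~\ref{lem:merge} for $A=\{f_e\mid e\in E\}$. By Lemma~\ref{lem:key}, $R(g)\notin N_e$ for every $e\in E$. So the given sets do not cover $2^\ka$.
\end{proof}

Above $\omega_1$ the existence of a guessing filter needs no extra hypothesis, by the following theorem of Shelah.

\begin{theorem}[\cite{Sh10}]\label{thm:Shelah}
If $\lambda$ is uncountable and $2^\lambda=\lambda^+$, then $\diamondsuit_{\lambda^+}$ holds. \qed
\end{theorem}

\begin{theorem}\label{thm:main}
Suppose that $\ka$ is a successor cardinal with $\ka^{<\ka}=\ka$. If $\ka>\omega_1$, or if $\ka=\omega_1$ and $\diamondsuit$ holds, then
$$\non(\Mk)\le\cov(\Mk).$$
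Consequently
$$\add(\Mk)=\bb_\ka\le\non(\Mk)\le\cov(\Mk)\le\dd_\ka=\cof(\Mk).$$
\end{theorem}
\begin{proof}
In both cases $\diamondsuit_\ka$ holds, in the first by Theorem~\ref{thm:Shelah}. By Lemma~\ref{lem:exist} there is a guessing filter $\F$. Theorems \ref{thm:non} and \ref{thm:cov} give
$$\non(\Mk)\le\bb_\F\le\cov(\Mk).$$
The rest follows from the theorem quoted in the introduction.
\end{proof}

Thus, at a successor cardinal $\ka>\omega_1$, the inequality $\cov(\Mk)<\non(\Mk)$ can hold only in the degenerate case $2^{<\ka}>\ka$. The new arrow cannot be reversed, because of the generalized Cohen model.

The cardinal $\bb_\F$ gives some further information. Recall that $\diamondsuit^*_\ka$ asserts the existence of a sequence $P$ such that every $G(\eta)$ contains a club.

\begin{corollary}
Suppose that $\ka$ is as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item There is a regular cardinal $\theta$ with $\non(\Mk)\le\theta\le\cov(\Mk)$. In particular, if the two invariants are equal, then their common value is regular.
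\item If $\lambda^\omega=\lambda$, then $\non(\Mk)\le\bb_{\F_X}\le\cov(\Mk)$ for every stationary $X\subseteq S^\ka_\omega$.
\item If $\diamondsuit^*_\ka$ holds, then $\non(\Mk)=\bb_\ka$.
\end{enumerate}
\end{corollary}
\begin{proof}
For 1, take $\theta=\bb_\F$ for a guessing filter $\F$. Item 2 follows from Lemma~\ref{lem:exist} and Theorems \ref{thm:non} and \ref{thm:cov}. Under $\diamondsuit^*_\ka$ the club filter is a guessing filter. Cummings and Shelah \cite{CS95} proved that the bounding number modulo the club filter is $\bb_\ka$, for every regular uncountable $\ka$. So Theorem~\ref{thm:non} gives $\non(\Mk)\le\bb_\ka$, and the converse inequality always holds.
\end{proof}

Item 3 is the first equality of \cite[Question 24]{BBFM}, under $\diamondsuit^*_\ka$.

The same construction applies to single forcing extensions. An element of $2^\ka$ is \emph{Cohen over $V$} if it has an initial segment in every dense subset of $2^{<\ka}$ that belongs to $V$. Khomskii, Koelbing, Laguzzi and Wohofsky \cite{KKLW} considered ${<}\ka$-distributive tree forcings that add a dominating function as a continuous image of the generic, and they proved that these add Cohen elements. They asked whether this is true of every ${<}\ka$-distributive forcing that adds a dominating function. The first item below answers the question for successor cardinals, including $\omega_1$. The second item shows that, when $\lambda^\omega=\lambda$, no such forcing can make the ground model meagre without adding Cohen elements, as random forcing does at $\omega$.

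\begin{theorem}\label{thm:ext}
Suppose that $\ka=\lambda^+=2^\lambda$, and that $W$ is a generic extension of $V$ with no new sequences of ordinals of length less than $\ka$. Each of the following implies that some element of $2^\ka\cap W$ is Cohen over $V$.
\begin{enumerate}
\item There is $h\in\ka^\ka\cap W$ such that $f\le^*h$ for all $f\in\ka^\ka\cap V$.
\item $\lambda^\omega=\lambda$ and $2^\ka\cap V$ is meagre in $W$.
\end{enumerate}
\end{theorem}
\begin{proof}
We work in $W$, with the maps $\varphi_\xi$ and $\pi_\beta$ chosen in $V$. The $\varphi_\xi$ still enumerate all extension maps with domain of size at most $\lambda$, and $R(g)\in V$ whenever $g\in V$.

\begin{claim}\label{cl:one}
Suppose that $(\eta_i)_{i<\lambda}$ is a sequence in $2^\ka$, and that for every total extension map $e\in V$ there is $i$ with $\eta_i\notin N_e$. Then some $\eta_i$ is Cohen over $V$.
\end{claim}
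\begin{proof}
Suppose not. For each $i$ choose a dense set $D_i\in V$ that contains no initial segment of $\eta_i$. The sequence $(D_i)_{i<\lambda}$ has length less than $\ka$, so it is in $V$. In $V$, choose for each $t$ a proper extension $e(t)$ that has an initial segment in every $D_i$; this is done in $\lambda$ steps. Then $e(t)\not\subset\eta_i$ for all $t$ and all $i$. So every $\eta_i$ is in $N_e$, a contradiction.
\end{proof}

It remains to find such a sequence in each case.

1. Enumerate $2^{<\ka}$ in $V$ as $\{u_\xi\mid\xi<\ka\}$, and let $Q_\delta=\{u_\xi\mid\xi<\delta\}$. We build strictly increasing sequences $(t^i_\nu)_{\nu<\ka}$ for all $i<\lambda$ simultaneously. We start from $t^i_0=\emptyset$ and take unions at limits. At stage $\nu$ choose $\delta_\nu\ge\nu$ such that $t^i_\nu\in Q_{\delta_\nu}$ for all $i<\lambda$, and let
$$t^i_{\nu+1}=\begin{cases}\varphi_{h^i(\delta_\nu)}(t^i_\nu)&\text{if }t^i_\nu\in\dom\varphi_{h^i(\delta_\nu)},\\ t^i_\nu{}^\frown0&\text{otherwise.}\end{cases}$$
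Put $\eta_i=\bigcup_{\nu<\ka}t^i_\nu$.

Let $e\in V$ be total, and define $f\in V$ by $\varphi_{f(\delta)}=e\rest Q_\delta$. Since $f+1\le^*h$, for every large enough $\nu$ there is $i<\lambda$ with $h^i(\delta_\nu)=f(\delta_\nu)$. For this $i$ we have $t^i_{\nu+1}=e(t^i_\nu)$. One and the same $i$ works for unboundedly many $\nu$, and then $\eta_i\notin N_e$.

2. By Lemma~\ref{lem:exist} there is $P\in V$ that has a guessing filter $\F$ in $W$. By Lemma~\ref{lem:basis} there is a total extension map $e^*\in W$ with $2^\ka\cap V\subseteq N_{e^*}$. Let $f\in\ka^\ka\cap V$. All the points $R(f^i)$ are in $V$, and hence in $N_{e^*}$. By Corollary~\ref{cor:attempts}, the set $\{\alpha\mid f_{e^*}(\alpha)<f(\alpha)\}$ is not positive. In other words, $h=f_{e^*}+1$ satisfies
$$f<_\F h\quad\text{for all }f\in\ka^\ka\cap V.$$
Put $\eta_i=R(h^i)$. If $e\in V$ is total, then $f_e\in V$, because $P\in V$. So $f_e<_\F h$, and a second application of Corollary~\ref{cor:attempts} gives $i$ with $\eta_i\notin N_e$.
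\end{proof}

One successor case is left open by Theorem~\ref{thm:main}. A model of CH with $\cov(\mathcal M_{\omega_1})<\non(\mathcal M_{\omega_1})$ would have to satisfy both $2^{\omega_1}>\omega_2$ and the failure of $\diamondsuit$. Adding a Cohen subset of $\omega_1$ forces $\diamondsuit$, and countably closed forcing preserves it (see \cite[Section 3]{HKM}). So no countably closed iteration that begins by adding such a set can produce this model.

\begin{Question}
Does CH alone imply $\non(\mathcal M_{\omega_1})\le\cov(\mathcal M_{\omega_1})$?
\end{Question}

\begin{thebibliography}{KKLW23}

\bibitem[BJ95]{BJ95}
T.~Bartoszy\'nski and H.~Judah, \emph{Set Theory: On the Structure of the Real Line}, A K Peters, 1995.

\bibitem[BHZ]{BHZ}
A.~Blass, T.~Hyttinen and Y.~Zhang, \emph{Mad families and their neighbors}, preprint.

\bibitem[Bre22]{Br22}
J.~Brendle, \emph{The higher Cicho\'n diagram in the degenerate case}, Tsukuba J. Math. \textbf{46} (2022), 255--269.

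\bibitem[BBFM18]{BBFM}
J.~Brendle, A.~Brooke-Taylor, S.-D.~Friedman and D.~Montoya, \emph{Cicho\'n's diagram for uncountable cardinals}, Israel J. Math. \textbf{225} (2018), 959--1010.

\bibitem[CS95]{CS95}
J.~Cummings and S.~Shelah, \emph{Cardinal invariants above the continuum}, Ann. Pure Appl. Logic \textbf{75} (1995), 251--268.

\bibitem[Gre76]{Gr76}
J.~Gregory, \emph{Higher Souslin trees and the generalized continuum hypothesis}, J. Symbolic Logic \textbf{41} (1976), 663--671.

\bibitem[Hyt06]{Hy06}
T.~Hyttinen, \emph{Cardinal invariants and eventually different functions}, Bull. London Math. Soc. \textbf{38} (2006), 34--42.

\bibitem[HKM16]{HKM}
T.~Hyttinen, V.~Kulikov and M.~Moreno, \emph{A Borel-reducibility counterpart of Shelah's Main Gap Theorem}, arXiv:1602.00605.

\bibitem[KKLW23]{KKLW}
Y.~Khomskii, M.~Koelbing, G.~Laguzzi and W.~Wohofsky, \emph{Laver trees in the generalized Baire space}, Israel J. Math. \textbf{255} (2023).

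\bibitem[Lan92]{La92}
A.~Landver, \emph{Baire numbers, uncountable Cohen sets and perfect-set forcing}, J. Symbolic Logic \textbf{57} (1992), 1086--1107.

\bibitem[MS]{MS}
P.~Matet and S.~Shelah, \emph{Positive partition relations for $P_\kappa(\lambda)$}, preprint.

\bibitem[She09]{Sh20}
S.~Shelah, \emph{On $\mathrm{CON}(\mathfrak d_\lambda>\mathrm{cov}_\lambda(\mathrm{meagre}))$}, arXiv:0904.0817.

\bibitem[She10]{Sh10}
S.~Shelah, \emph{Diamonds}, Proc. Amer. Math. Soc. \textbf{138} (2010), 2151--2161.

\bibitem[vdV25]{vdV}
T.~van der Vlugt, \emph{The horizontal direction}, arXiv:2503.04471.

\end{thebibliography}

\end{document}
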